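\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\ul}{\underline}
\newcommand{\giv}{\,|\,}

\begin{document}

\title{Conformal removability of $\SLE_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the range of $\SLE_6$, the scaling limit of the interface in critical percolation, is a.s.\ conformally removable. We obtain this by showing that the adjacency graph of its complementary components is a.s.\ connected. Connectivity was known for $\kappa \in (4,\kappa_0]$ with $\kappa_0 \approx 5.62$, and it is known to fail for $\kappa$ close to $8$. The result settles the case $\kappa=6$ of questions of Sheffield and of Duplantier, Miller and Sheffield. It also implies that the conformal welding of two independent $3/2$-stable looptrees of quantum disks is unique. The proof bounds the rate at which an exploration of the graph dies out by a smaller multiple of the same rate.
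\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm}

\section{Introduction}

Schramm's $\SLE_\kappa$ curves \cite{Sch} are simple for $\kappa \leq 4$, touch themselves for $\kappa \in (4,8)$, and fill space for $\kappa \geq 8$ \cite{RS}. This paper concerns $\kappa = 6$, the scaling limit of the exploration path of critical site percolation on the triangular lattice \cite{Smi,CN}.

These curves also appear as the seams along which Liouville quantum gravity surfaces are conformally welded. For $\kappa \leq 4$ the two pieces being welded are disks or half-planes \cite{She,HP}. For $\kappa \in (4,8)$ they are $\kappa/4$-stable looptrees whose loops are filled with quantum disks \cite{DMS}. A closed set $X \subseteq \C$ is \emph{conformally removable} if each homeomorphism of $\C$ that is conformal off $X$ is conformal everywhere. A welding with a removable seam is the only solution to its welding problem. This led Sheffield to ask which $\SLE_\kappa$ curves are removable \cite[Question~8]{She}.

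For $\kappa<4$ removability follows from \cite{RS,JS}. Kavvadias, Miller and Schoug proved it for $\kappa=4$ \cite{KMS1}, by means of a criterion which also applies to sets with infinitely many complementary components. In the range $\kappa \in (4,8)$ they used this criterion to reduce the question to a percolation problem. Call the components of the complement of the curve \emph{bubbles}, and join two bubbles by an edge when their boundaries meet. The main theorem of \cite{KMS2} is the following statement.
\begin{quote}
\emph{If $\kappa \in (4,8)$ and the adjacency graph of the bubbles of $\SLE_\kappa$ is a.s.\ connected, then the range of $\SLE_\kappa$ is a.s.\ conformally removable.}
\end{quote}
Whether the graph is connected is \cite[Question~11.2]{DMS}, and the answer depends on $\kappa$. Gwynne and Pfeffer \cite{GP} proved connectivity for $\kappa \in (4,\kappa_0]$, where $\kappa_0 \approx 5.62$. Liu and Zhuang \cite{LZ} proved that for $\kappa$ near $8$ the range contains a topological Sierpi\'nski carpet, so that the graph is disconnected and the range is not removable. Percolation lies between these two regimes, and we show that it belongs to the first.

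\begin{theorem}
\label{thm:removable}
The range of an $\SLE_6$ in $\h$ from $0$ to $\infty$ is a.s.\ conformally removable.
\end{theorem}

In particular the welding of two independent $3/2$-stable looptrees of $\sqrt{8/3}$-quantum disks is unique, with no assumption on the competing seam. (Uniqueness under regularity assumptions on the seam was proved in \cite{MMQ}.) Since Sierpi\'nski carpets are never removable \cite{Nta}, it also follows that the range of $\SLE_6$ contains no such carpet. By the theorem of \cite{KMS2} quoted above, Theorem~\ref{thm:removable} is a consequence of the next result, whose proof occupies the rest of the paper.

\begin{theorem}
\label{thm:connected}
The adjacency graph of the bubbles of an $\SLE_6$ in $\h$ from $0$ to $\infty$ is a.s.\ connected.
\end{theorem}

Our argument uses identities which are special to $\kappa=6$, and we make no claim for other values of $\kappa$. It ends with an inequality between explicit functions of one variable. The numerical input, which includes three values of explicit integrals, is collected in Appendix~\ref{app:constants}.

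\subsection*{Outline and strategy}

As in \cite{GP}, we encode the curve by two independent stable processes and move through the graph in the order in which bubbles are closed off. A bubble which has been reached leaves \emph{marks} on the opposite side of the curve, and any bubble that later swallows a mark is reached in turn. The path of \cite{GP} always follows the deepest mark left by the latest bubble. At $\kappa=6$ the logarithm of its scale has drift $-2\pi/(3\sqrt3)$ per step, so this path dies out.

While the path waits for its mark to be swallowed, other bubbles are closed off above that mark. If we could use all of their marks, the drift would be exactly $0$. Most of these bubbles are not known to be reached. However, by planarity they may be treated as if they were, as long as some other exploration is still alive (Lemma~\ref{lem:planarity}). We therefore launch auxiliary explorations, which we call \emph{scouts}, and replace each one when it dies.

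Suppose that a scout survives for $\Fm$ units of logarithmic scale on average. Deaths then occur at rate at most $1/\Fm$, so the path has a negative drift of order $1/\Fm$. A walk with such a drift climbs to a height of order $\Fm$ before it escapes to $-\infty$. But the path is itself part of an exploration with the law of a scout. Once the constants are computed, this yields $\Fm \geq \Fm + 1/10$, and hence $\Fm=\infty$.

Section~\ref{sec:prelim} contains the facts on stable processes that we need. The exploration is defined in Section~\ref{sec:exploration}, and the scouts are analyzed in Section~\ref{sec:step}. In Section~\ref{sec:submartingale} we construct a submartingale along the path. Theorem~\ref{thm:connected} is proved in Section~\ref{sec:conclusion}.

\subsection*{Notation}
We write $\log^+ x = \max(\log x,0)$ and $x_+ = \max(x,0)$. Filtrations are complete and right-continuous, and they include any auxiliary randomness from the time it is used.

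\section{Preliminaries}
\label{sec:prelim}

\subsection{$\SLE_6$ and stable processes}

Let $L$ and $R$ be independent $3/2$-stable L\'evy processes with only downward jumps, started from $0$. A jump time $t$ of $R$ is called a \emph{right bubble}, and its \emph{boundary} is
\[ \partial t = \{ u \in [0,t) : R_t < R_u \leq R_s \text{ for all } s \in [u,t) \}. \]
\emph{Left bubbles} and their boundaries are defined in the same way from $L$. Two bubbles are \emph{adjacent} if their boundaries intersect.

By \cite[Theorem~1.18]{DMS} (see also \cite[Section~2]{GP}), we can couple $(L,R)$ with an $\SLE_6$ curve $\eta$, parameterized by quantum natural time, so that the following holds. The components of $\h \setminus \eta$ are in bijection with the jump times of $L$ and $R$, and if $u \in \partial t$ then $\eta(u)$ lies on the boundary of the component which corresponds to $t$. It is therefore enough to show that the jump times form a connected graph. We use nothing else about $\SLE$.

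\subsection{A two-dimensional subordinator}

By a \emph{chain} we mean a driftless subordinator $(A,B)$ in the quadrant whose L\'evy measure is a multiple of $(p+f)^{-5/2}\,dp\,df$. Up to a constant factor its Laplace exponent is
\begin{equation}
\label{eqn:Phi}
\Phi(a,b) = \frac{a^{3/2}-b^{3/2}}{a-b} = \frac{a+\sqrt{ab}+b}{\sqrt a+\sqrt b}.
\end{equation}
The range of a chain is scale invariant and symmetric in the two coordinates. Consider the jump at which $A$ passes a level $\ell$. Let $o(\ell)$ be the overshoot of $A$, let $F^-(\ell)$ and $F(\ell)$ be the values of $B$ just before and just after this jump, and set $f(\ell) = F(\ell)-F^-(\ell)$. We omit the argument when $\ell=1$.

\begin{lemma}
\label{lem:chain}
\begin{enumerate}[(i)]
\item\label{it:split} The ratio $o/(o+f)$ is uniform on $(0,1)$ and independent of $(o+f,F^-)$. Both $o$ and $f$ have density $1/(\pi\sqrt x(1+x))$. In particular $\E[f^\theta] = \sec(\pi\theta)$ for $|\theta|<1/2$, and $\E[\log o]=0$.
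\item\label{it:mixture} Given the chain before the passage, the law of $f$ is a mixture of exponential laws.
\item\label{it:laplace} If $\ell$ is an independent exponential variable of mean $1$, then $F^-(\ell)$ and $f(\ell)$ are independent. Their Laplace transforms at $x^2$ are $(1+x)/(1+x+x^2)$ and $1/(1+x)$ respectively.
\item\label{it:mellin} The variable $F$ has density $\sqrt x/(\pi(1-x+x^2))$, and $F^-$ has the law of $1/F$. For $\theta \in (-3/2,1/2)$,
\[ \varphi(\theta) := \E[F^\theta] = \frac{\sin((1+2\theta)\pi/3)}{\sin(\pi/3)\cos(\pi\theta)}. \]
In particular $\E[F^-] = 1$ and $\varphi(\theta-1) = \varphi(-\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on the chain before the passage, and let $y$ be the distance from $A$ to the level. By the compensation formula $(o,f)$ has density proportional to $(y+o+f)^{-5/2}$, which gives the first claim of~\eqref{it:split}. The law of $o$ is the overshoot law of a $1/2$-stable subordinator. The conditional density of $f$ is proportional to $(y+f)^{-3/2}$, which is the density of an exponential variable with a Gamma distributed rate. This gives~\eqref{it:mixture}.

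Passage over an exponential level acts as a killing. Hence $F^-(\ell)$ and $f(\ell)$ are independent, and
\[ \E[e^{-x^2F^-(\ell)}] = \frac{\Phi(1,0)}{\Phi(1,x^2)}, \qquad \E[e^{-x^2F(\ell)}] = 1-\frac{\Phi(0,x^2)}{\Phi(1,x^2)} = \frac{1}{1+x+x^2}. \]
This is~\eqref{it:laplace}. For~\eqref{it:mellin}, take Mellin transforms of these two identities, using scaling and the formula
\[ \int_0^\infty \frac{x^{\mu-1}\,dx}{1+2x\cos t+x^2} = \frac{\pi\sin((1-\mu)t)}{\sin(\mu\pi)\sin t} \]
with $t=\pi/3$. The same formula with $t=2\pi/3$ identifies the density.
\end{proof}

From now on, for $\theta \in (0,1/2)$ we write
\[ \varphi_\pm = \varphi(\pm\theta) \qquad\text{and}\qquad c = \E[F^\theta - f^\theta] = \varphi_+ - \sec(\pi\theta). \]

\subsection{Ladder bubbles and cut times}
\label{subsec:ladder}

A right bubble $t$ is a \emph{ladder bubble} if $R_t < \inf_{[0,t)} R$. It ends an excursion of $R$ above its running infimum. Its \emph{front} is the part of $\partial t$ that lies in this excursion. Set $p = \inf_{[0,t)} R - R_t$ and $f = R_{t-} - \inf_{[0,t)}R$. We call $f$ the \emph{length} of the front.

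We use two standard facts from fluctuation theory \cite[Chapters~VI and~VII]{Ber}, \cite{DK}. First, the pairs $(p,f)$ are the jumps of a chain, which we call the \emph{ladder chain}. Second, given the ladder chain the excursions are independent, and the reversal $s \mapsto R_{t-} - R_{(t-s)-}$ of an excursion with front length $f$ is a copy of $R$ run until it first hits $f$.

Fix $d>0$ and let $\sigma = \sigma_d$ be the first time that $R < -d$. Concatenate the reversed excursions in $[0,\sigma]$, beginning with the last one. Given the ladder chain, this produces a copy $\wh R$ of $R$ run until it hits $F(d)$. The process $\wh L_s = L_\sigma - L_{(\sigma-s)-}$ is an independent copy of $L$.

A \emph{cut time} is a time $u \leq \sigma$ in the front of a ladder bubble such that $L \geq L_u$ on $[u,\sigma]$. Cut times correspond to times at which $\wh R$ and $\wh L$ are both at their running maxima. We call these two maxima the \emph{position} and the \emph{depth} of the cut time. Thus the depth is $L_\sigma - L_u$, and the position is the total front length between $u$ and $\sigma$.

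\begin{lemma}
\label{lem:cut}
The pairs $(\wh R,\wh L)$ at the simultaneous maxima form the range of a chain $(V,U)$, which is independent of the ladder chain.
\end{lemma}
\begin{proof}
By the strong Markov property they form the range of a subordinator, and we need only find its Laplace exponent. Normalize so that the hitting time $T_x$ of $x$ by $\wh R$ satisfies $\E[e^{-\lambda T_x}] = e^{-x\lambda^{2/3}}$. Kill $\wh R$ and $\wh L$ at independent exponential levels of rates $a$ and $b$. Their sets of record times are then independent regenerative sets with renewal densities $u_a$ and $u_b$, where $u_a$ has Laplace transform $1/(a+\lambda^{2/3})$.

These densities are continuous and square integrable. The intersection of the two sets therefore has renewal density proportional to $u_au_b$ \cite{Haw,FFM}. Comparing the behavior at time $0$ shows that the constant does not depend on $(a,b)$. So the reciprocal of the Laplace exponent is a multiple of $\int u_au_b$. By Plancherel's theorem, with $\omega = e^{i\pi/3}$,
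\[ \int_0^\infty u_au_b\,ds = \frac{3}{2\pi}\,\mathrm{Re}\int_0^\infty \frac{\sqrt\mu\,d\mu}{(a+\omega\mu)(b+\overline\omega\mu)} = \frac32\,\mathrm{Re}\,\frac{1}{\sqrt{a\overline\omega}+\sqrt{b\omega}} = \frac{3\sqrt3}{4\,\Phi(a,b)}. \qedhere \]
\end{proof}

Let $U(v)$ be the largest value of $U$ among the points of this chain with $V \leq v$. By Lemma~\ref{lem:chain} it has the law of $v/F$, so
\begin{equation}
\label{eqn:U}
\E[U(v)^\theta] = \varphi_- v^\theta.
\end{equation}
The positions which belong to no front form a Lebesgue null set. Hence, if $v$ is an endpoint of a front, then $U(v)$ is a.s.\ the depth of a cut time. The deepest of all cut times has depth $U(F(d))$. This has the law of $d\,F/F'$ with $F'$ an independent copy of $F$, so its logarithm has mean $\log d$. This is the zero drift mentioned in the introduction.

Finally, set $\Xi = L_{\sigma_1} - \inf_{[0,\sigma_1]}L$. By duality and scaling, $\Xi$ has the law of $F\,(T_1/T_1')^{2/3}$, where $F$, $T_1$ and the copy $T_1'$ of $T_1$ are independent. Therefore
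\begin{equation}
\label{eqn:rho}
\rho(\theta) := \E[\Xi^\theta] = \varphi(\theta)\,\frac{3\sin(2\pi\theta/3)}{2\sin(\pi\theta)} \quad\text{for}\quad \theta \in (-1,1/2).
\end{equation}
All of the above may be applied from any stopping time, and with the roles of $L$ and $R$ exchanged.

\section{The exploration}
\label{sec:exploration}

Let $M \subseteq (0,\infty)$ be a bounded set of \emph{initial depths}. The \emph{exploration from $M$} is defined as follows. A left bubble $t$ is \emph{reached} if there is $x \in M$ with $L \geq -x$ on $[0,t)$ and $L_t < -x$. Inductively, a bubble $t'$ is reached if it is adjacent to a reached bubble $t<t'$. The \emph{lifetime} $\zeta$ is the supremum of the reached bubbles.

A \emph{left mark at time $s$} is one of the following.
\begin{itemize}
\item An initial depth $x$ such that $L \geq -x$ on $[0,s]$. Its depth at time $s$ is $L_s+x$.
\item A time $u$ in the boundary of a reached right bubble $t \leq s$ such that $L \geq L_u$ on $[u,s]$. Its depth at time $s$ is $L_s - L_u$.
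\end{itemize}
\emph{Right marks} are defined symmetrically, except that there are no initial ones.

If $\zeta>s$ then there is a mark at time $s$. To see this, follow a sequence of reached bubbles which ends after $s$, and consider the first term after $s$. Conversely, choose a mark of positive depth at a stopping time. The relevant process a.s.\ first passes below its level by a jump with positive overshoot, and this jump is a reached bubble. We say that the jump \emph{swallows} the mark. Applying these two observations at rational times shows that $\zeta$ is a stopping time.

The \emph{standard exploration} is the exploration from $M = \{U_s : V_s \leq 1\} \setminus \{0\}$, where $(V,U)$ is a chain independent of $(L,R)$. For the standard exploration we set
\[ Z = -\inf_{[0,\zeta]} R \qquad\text{and}\qquad \Fm = \E[\log^+ Z] \in [0,\infty]. \]

Standard explorations occur inside every exploration. Suppose that at a stopping time we choose a right mark, and wait for the bubble $t$ which swallows it. Define ladder bubbles and cut times starting from that stopping time, and let $f$ be the length of the front of $t$. The cut times in this front are left marks at time $t$. By Lemma~\ref{lem:cut}, the exploration started at time $t$ from their depths is a standard exploration scaled by the factor $f$. We say that it is \emph{launched} from $t$. Every bubble that it reaches is also reached by the original exploration.

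The main step in the proof of Theorem~\ref{thm:connected} is the following.

\begin{proposition}
\label{prop:survival}
The standard exploration a.s.\ has $\zeta=\infty$.
\end{proposition}

The next lemma is the only place in its proof where planarity enters.

\begin{lemma}
\label{lem:planarity}
Let $u<\zeta$ lie in the boundary of a ladder bubble $t$ of $R$. Let $s \geq t$, and suppose that $L \geq L_u$ on $[u,s]$. Then at time $s$ there is a left mark of depth at least $L_s - L_u$.
\end{lemma}
\begin{proof}
There is a mark at time $u$. If it is a left mark, then its level is at most $L_u$, so it is still a mark at time $s$ and has the required depth. Otherwise it is a time $u' \in [0,u]$ with $R \geq R_{u'}$ on $[u',u]$. In this case $R \geq R_{u'}$ on $[u',t)$ because $u \in \partial t$, and $R_t < R_{u'}$ because $t$ is a ladder bubble. Hence $u' \in \partial t$. So $t$ is reached, and $u$ is itself a left mark at time $s$.
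\end{proof}

\section{One step of the path}
\label{sec:step}

The purpose of this section is to define a step of our path, and to bound the amount by which it falls short of the ideal step with zero drift. Throughout we fix $\theta \in (0,0.16]$ and assume that $0<m<\Fm$.

\subsection{Setup}
\label{subsec:setup}

Shift time so that the step begins at time $0$. The input consists of a set $M$ of depths of right marks, called the \emph{sources}, and one further right mark, called the \emph{reserve}. We write $U = \max M$ and $d = U+W$ for the depth of the reserve, where $W \geq 0$. The step ends at the time $\sigma=\sigma_d$ at which the reserve is swallowed. Let $\xi$ be the start of the excursion of $R$ that ends at $\sigma$.

Choose a small number $\lambda>0$, whose law will be specified below. Wait until the first source of depth greater than $\lambda$ is swallowed, and launch an exploration from the bubble that swallows it. This is the first \emph{scout}. When a scout dies, take the first source which lies below the current infimum of $R$, wait until it is swallowed, and launch the next scout. Continue until time $\sigma$ or until there are no more sources. We will see that only finitely many scouts are launched.

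Call a time \emph{protected} if it lies in the excursion of a bubble from which a scout is launched, in the lifetime of a scout, or in $[\xi,\sigma]$. The remaining times in $[0,\sigma]$ form finitely many intervals, which we call \emph{gaps}. Let $D$ be the largest depth of a cut time, and let $D^*$ be the largest depth of a protected cut time.

The output of the step has the same form as its input, with left and right exchanged. The new set of sources $M'$ consists of the depths of the cut times in the front of $\sigma$. We set $U' = \max M'$. To define the new reserve, consider the earliest protected time $u<\xi$ which lies in a front and satisfies $L \geq L_u$ on $[u,\xi]$. There is a left mark at time $\xi$ of depth at least $L_\xi - L_u$. Indeed, if $u$ lies in the front of a launching bubble then $u$ is such a mark. Otherwise we apply Lemma~\ref{lem:planarity} to the scout which is alive at time $u$. Select one such mark, as a measurable function of the history up to time $\xi$. If it is still a mark at time $\sigma$, it is the new reserve. If it is not, or if there is no such $u$, the new reserve is the deepest new source. Writing $d'$ for the depth of the new reserve, we have
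\[ U' \leq D^* \leq D \qquad\text{and}\qquad D^* \leq d'. \]

We have no control over how much larger $d'$ is than $D^*$. The following lemma shows that this excess carries no information about the new sources.

\begin{lemma}
\label{lem:independence}
After enlarging the probability space, there is a $\sigma$-algebra $\CG$ which contains the history up to time $\xi$ and has the following properties. The differences $d'-U'$ and $D^*-U'$ are $\CG$-measurable. Given $\CG$, the set $M'$ has the law of $\{U_s : V_s \leq f\} \setminus \{0\}$, where $(V,U)$ is a chain and $f$ is an independent exponential variable with a $\CG$-measurable rate.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:chain}\eqref{it:mixture}, we can adjoin a random variable $r$ such that, given $r$ and the history up to time $\xi$, the length of the front of $\sigma$ is exponential with rate $r$. The reversal $(\wh R,\wh L)$ of the last excursion is then a Markov process, killed when the maximum of $\wh R$ passes an exponential level. Split it at its last simultaneous maximum. By the last-exit decomposition, the first piece and the increments of the second piece are independent. The first piece determines $M'$.

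Let $\Delta = L_\sigma - L_\xi$. A level of depth $x$ at time $\xi$ is not passed by $L$ before time $\sigma$ if and only if $x+\Delta \geq \sup \wh L$, the supremum being taken over the last excursion. In that case its depth at time $\sigma$ exceeds $U'$ by $x+\Delta-U'$. Both the event and the excess are determined by $x$ and the increments of the second piece. So we let $\CG$ be generated by $r$, these increments, and the history up to time $\xi$.
\end{proof}

\subsection{The cost of a gap}

\begin{lemma}
\label{lem:gap}
Let $T$ be a stopping time at which the running infimum of $R$ is at distance $x>0$ above $-d$, and let $g \in (0,x]$ be known at time $T$. Let $v_2$ be the total front length in $[T,\sigma]$. Let $v_1$ be the part of it which belongs to the first bubble that lowers this infimum by more than $g$ in total, or to later bubbles. Then
\[ \E[U(v_2)^\theta - U(v_1)^\theta \giv \CF_T] \leq \varphi_-\, c\, g\, x^{\theta-1}. \]
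\end{lemma}
\begin{proof}
Let $h \geq 0$ be the height of $R_T$ above the running infimum, and consider the ladder chain started at time $T$. The fronts counted in $v_2-v_1$ are those of the jumps which take its first coordinate into $(h,h+g)$. By~\eqref{eqn:U}, it suffices to bound $\E[v_2^\theta - v_1^\theta \giv \CF_T]$ by $c\,g\,x^{\theta-1}$.

By scaling, the expected number of jumps of a chain which end at a level in $dy$ and have front length in $df$ has the form $y^{-2}n(f/y)\,dy\,df$. Since $\E[F^-(y)] = y$, the measure $t\,n(t)\,dt$ has total mass $1$. Let $\Theta$ be the product of a sample from this measure and an independent uniform variable on $(0,1)$.

A jump with front length $f$ which ends at level $h+z$ contributes $(f+v)^\theta - v^\theta$ to $v_2^\theta - v_1^\theta$. Here $v$ is the front length which follows it, and $v$ is an independent copy of $(x-z)F$. Hence
\[ \E[v_2^\theta - v_1^\theta \giv \CF_T] = \int_0^g \theta\,\E\big[((h+z)\Theta + (x-z)F)^{\theta-1}\big]\,dz. \]
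This is largest when $h=0$. In that case the integrand is a convex function of $z$, so its average over $(0,g)$ is a convex function of $g \in (0,x]$. As $g \to 0$ the average tends to $\theta\varphi(\theta-1)x^{\theta-1} = \theta\varphi_-x^{\theta-1}$. At $g=x$ it equals $c\,x^{\theta-1}$. The lemma follows since $\theta\varphi_- \leq c$ by~\eqref{eqn:A2}.
\end{proof}

\subsection{The total cost}

For $y \in (0,U)$ let $g(y)$ be the distance from $y$ to the next larger point of $M$, and set
\[ j(M) = \int_0^U g(y)\,(U-y)^{\theta-1}\,\frac{dy}{y}. \]

\begin{lemma}
\label{lem:scouts}
Suppose that $M = \{U_s : V_s \leq f\} \setminus \{0\}$ for a chain $(V,U)$. Assume either that $f$ is an independent exponential variable and $W$ is a constant, or that $f=1$ and $W=0$. Then the law of $\lambda$ can be chosen so that
\[ \E[D^\theta - (D^*)^\theta] \leq \frac{\varphi_-\,c}{m}\,\E\big[j(M) + d^\theta\log(d/U)\big]. \]
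\end{lemma}
\begin{proof}
\noindent{\it Step 1. Reduction to the gaps.}
Every cut time deeper than $D^*$ lies in a gap. Therefore $D^\theta - (D^*)^\theta$ is at most the sum over the gaps of the increments of $v \mapsto U(v)^\theta$. There is an initial gap, and at most one further gap for each death of a scout.

Suppose that the $n$th scout is launched by the source with coordinates $(V_n,U_n)$, and that it dies when the infimum of $R$ is at distance $\Delta_n$ below that source. Nothing up to this time depends on the chain beyond $(V_n,U_n)$. Extend the definition of $g$ by setting $g(y) = d-y$ for $y \in [U,d)$, and put
\[ k(y) = \varphi_-\,c\,\E\big[g(y)(d-y)^{\theta-1}\one_{\{y<d\}}\big]. \]
When $f$ is exponential, the sources and the reserve seen from $U_n$ have the same law as they do seen from $0$. So by Lemma~\ref{lem:gap} the $n$th death contributes at most $\E[k(\Delta_n)]$. When $f=1$ and $W=0$, scaling gives the bound $\E[k(\Delta_n/(1-V_n))\one_{\{V_n<1\}}]$ instead. Note that
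\begin{equation}
\label{eqn:k}
\int_0^\infty k(y)\,\frac{dy}{y} \leq \varphi_-\,c\,\E\big[j(M)+d^\theta\log(d/U)\big].
\end{equation}

\noindent{\it Step 2. Growth of the scale.}
Run the same procedure indefinitely, using the whole range of the chain as sources. This agrees with the original procedure for as long as the latter continues. Let $o_n$ and $f_n$ be the overshoot and front length at the $n$th launch, and set $s_n = o_n+f_n$. If some scout lives forever, we set all later $o_n$ equal to $\infty$.

We have $\Delta_n = o_n+f_nZ_n$, where $Z_n$ is a copy of $Z$. The next source lies at distance $\Delta_no_n'$ below the infimum of $R$, where $o_n'$ is a copy of $o$. Hence $s_{n+1} \geq \Delta_no_n'S_{n+1}$, where $S_{n+1}$ is a copy of $o+f$. By Lemma~\ref{lem:chain}\eqref{it:split}, all of the variables $o_n/s_n$, $Z_n$, $o_n'$, $S_{n+1}$ are independent. Thus the increments $\log(s_{n+1}/s_n)$ dominate i.i.d.\ variables with mean
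\[ \E\Big[\log\frac{o+fZ}{o+f}\Big] + \E[\log o] + \E[\log(o+f)] = \E\Big[\log\Big(1+\frac{f}{o}Z\Big)\Big] \geq \E[\log(1+Z)] \geq \Fm. \]
For the first inequality we applied Jensen's inequality in the variable $\log(f/o)$, which has mean $0$. It follows that a.s.\ $\liminf_n n^{-1}\log o_n \geq \Fm$. In particular, only finitely many scouts are launched before $\sigma$.

\noindent{\it Step 3. Averaging over $\lambda$.}
Fix $m' \in (m,\Fm)$. Let $\log(1/\lambda)$ be uniform on $[0,N]$, and set $n_N = \lfloor N/m' \rfloor$. Given $\lambda$, the pair $(\Delta_n,V_n)$ has the law of $\lambda$ times the same pair for the value $\lambda=1$. So each death contributes at most $N^{-1}\int_0^\infty k(y)\,dy/y$. In the case $f=1$ we use here that $y = \lambda\Delta/(1-\lambda V)$ satisfies $d\lambda/\lambda \leq dy/y$. The first $n_N$ deaths therefore contribute at most $1/m'$ times the right side of~\eqref{eqn:k}.

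Later deaths matter only on the event $\{o_{n_N} \leq d\}$. By Step~2 its probability tends to $0$ as $N \to \infty$. Since $D^\theta$ is integrable, so does its contribution. The contribution of the initial gap also tends to $0$, by Lemma~\ref{lem:gap} with $T=0$ and because $M$ accumulates at $0$. As $m'>m$, the lemma holds for all large $N$.
\end{proof}

\section{A submartingale along the path}
\label{sec:submartingale}

\subsection{Setup and main statement}

Let $J = \E[j(M)]$ for $M = \{U_s : V_s \leq 1\} \setminus \{0\}$. For a step with $d=1$, set
\[ K = \E\big[j(M') + D^\theta\log(D/U')\big]. \]
Neither $J$ nor $K$ depends on the scouts. Both are explicit functions of $\theta$, which we estimate in Appendix~\ref{app:constants}. Define
\[ u = \frac{\varphi_-\,c}{\theta m} \qquad\text{and}\qquad w = \frac{u}{1+u}. \]
For the standard exploration and $y>0$, let
\[ H_y = L_{\sigma_y} - \min\Big(\inf_{[0,\sigma_y]}L,\,-\max M\Big). \]
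Every left mark at time $\sigma_y$ has depth at most $H_y$.

\begin{proposition}
\label{prop:level}
\begin{enumerate}[(i)]
\item\label{it:start} If $\theta=0.18$, then $\E[H_y^\theta\one_{\{\sigma_y \leq \zeta\}}] \geq \cos(\pi\theta)$ for all $y>0$.
\item\label{it:main} Suppose that $\theta \in (0,0.16]$, that $2.89 \leq m<\Fm$, and that
\begin{equation}
\label{eqn:condition}
\varphi_+\varphi_- - 1 \geq w\,\theta K.
\end{equation}
Then $\E[H_y^\theta\one_{\{\sigma_y \leq \zeta\}}] \geq (\varphi_- - w\theta J)/(\varphi_+\varphi_-)$ for all $y>0$.
\end{enumerate}
\end{proposition}

\subsection{A deeper reserve does no harm}

A deeper reserve leaves a longer stretch without sources, so we must check that it is nonetheless an advantage. Let $U = U(f)$ with $f$ exponential of mean $1$. For $W \geq 0$ set
\[ a(W) = \E[(U+W)^\theta], \qquad \chi(W) = \E[(U+W)^\theta\log(1+W/U)]. \]
Define $\psi = a - w\theta\chi$ and $\wh\psi = (1-w\theta m)a$.

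\begin{lemma}
\label{lem:monotone}
If $\theta \in (0,0.16]$ and $m \geq 2.89$, then $\max(\psi(W),\wh\psi(W)) \geq \psi(W_1)$ whenever $0 \leq W_1 \leq W$.
\end{lemma}
\begin{proof}
Set $W_* = 3e^m$. The function $\wh\psi$ is increasing, since $w\theta m = (1-w)\varphi_-c<1$. So it suffices to show that $\wh\psi \geq \psi$ on $[W_*,\infty)$ and that $\psi$ is increasing on $[0,W_*]$.

Let $W \geq W_*$. Under the law weighted by $(U+W)^\theta$, the mean of $U$ is at most $\E[U+U^{1+\theta}] = 1+\Gamma(2+\theta)\varphi_+ \leq 3$. Jensen's inequality gives $\chi(W) \geq a(W)\log(1+W/3) \geq m\,a(W)$. This is the first claim.

For the second claim, note that
\[ \psi'(W) = \theta\,\E\big[(U+W)^{\theta-1}\big(1-w-w\theta\log(1+W/U)\big)\big]. \]
By~\eqref{eqn:A2} we have $(1-w)/(w\theta) = m/(\varphi_-c) \geq 7.5m \geq m+18$. So we must show that the mean of $\log(1+W/U)$, under the law weighted by $(U+W)^{\theta-1}$, is at most $m+18$.

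We have $\p[U \leq t] = \E[1-e^{-tF}]$. The density of $F$ is at most $4x^{-3/2}/(3\pi)$ everywhere, and at least $x^{-3/2}/\pi$ for $x \geq 1$. Hence $0.4\sqrt t \leq \p[U \leq t] \leq 1.51\sqrt t$ for $t \leq 1$. With $v = \min(W,1)$ it follows that
\[ \E[(U+W)^{\theta-1}\log^+(v/U)] \leq 3.02\,W^{\theta-1}\sqrt v \qquad\text{and}\qquad \E[(U+W)^{\theta-1}] \geq 0.2\,W^{\theta-1}\sqrt v. \]
Since $\log(1+W/U) \leq \log 2+\log^+W+\log^+(v/U)$, the weighted mean is at most $0.7+(m+1.1)+15.1 < m+18$ for $W \leq W_*$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:level}}

We first prove~\eqref{it:main}. Take the initial depths of the standard exploration as the sources, and the deepest of them as the reserve. Then iterate the step of Section~\ref{subsec:setup}, exchanging left and right each time. The odd steps wait for $L$ and the even steps wait for $R$. At the start of each step the law of $\lambda$ is chosen by Lemma~\ref{lem:scouts}, which applies conditionally on $\CG$ by Lemma~\ref{lem:independence}.

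Let $\tau_k$ be the end of step $k$, with $\tau_0=0$, and let $\CF_k$ be the history up to $\tau_k$. Write $M_k$, $U_k$, $d_k$, $D_k$, $D_k^*$, $\xi_k$, $\CG_k$ for the objects produced by step $k$. Each $\tau_k$ with $k \geq 1$ is a reached bubble, so $\tau_k \leq \zeta$. Set
\[ \Lambda_k = \E[D_{k+1}^\theta - (D_{k+1}^*)^\theta \giv \CF_k] \qquad\text{and}\qquad N_k = d_k^\theta - (1-w)\Lambda_k. \]
Since $(1-w)u = w$, Lemma~\ref{lem:scouts} gives $\E[N_0] \geq \varphi_- - w\theta J$.

\noindent{\it Step 1. Replacing the reserve by $D_k^*$.}
For $k \geq 1$ define
\[ h_k(x) = x^\theta\big(1-w\theta\log(x/U_k)\big) \qquad\text{and}\qquad \ul N_k = h_k(D_k^*) - w\theta\,j(M_k). \]
We claim that
\begin{equation}
\label{eqn:step1}
\E[N_k \giv \CG_k] \geq \E[\ul N_k \giv \CG_k].
\end{equation}
By scaling we may assume that the rate in Lemma~\ref{lem:independence} is $1$. Let $W = d_k-U_k$ and $W_1 = D_k^*-U_k$, so that $W \geq W_1$. Lemma~\ref{lem:scouts} gives
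\[ \E[N_k \giv \CG_k] \geq \psi(W) - w\theta\,\E[j(M_k) \giv \CG_k]. \]
Since $D_{k+1}^* \geq U_{k+1}$, we also have $\Lambda_k \leq \varphi_-c\,d_k^\theta$, and hence $\E[N_k \giv \CG_k] \geq \wh\psi(W)$. As $\psi(W_1) = \E[h_k(D_k^*) \giv \CG_k]$, Lemma~\ref{lem:monotone} implies~\eqref{eqn:step1}.

\noindent{\it Step 2. The submartingale inequality.}
For $x \geq U_k$ we have $h_k'(x) \leq (1-w)\theta x^{\theta-1}$. Thus
\[ h_k(D_k^*) \geq h_k(D_k) - (1-w)\big(D_k^\theta-(D_k^*)^\theta\big). \]
By Lemma~\ref{lem:cut}, the definition of $K$, and~\eqref{eqn:condition},
\begin{equation}
\label{eqn:step2}
\E[\ul N_k \giv \CF_{k-1}] \geq (\varphi_+\varphi_- - w\theta K)\,d_{k-1}^\theta - (1-w)\Lambda_{k-1} \geq N_{k-1}.
\end{equation}

\noindent{\it Step 3. Optional stopping.}
Let $\nu$ be the first $k$ with $\tau_k \geq \sigma_y$. Set $N_k^* = \ul N_k$ if $k$ is odd and $\sigma_y \leq \xi_k$, and $N_k^* = N_k$ otherwise. This choice is $\CG_k$-measurable, and $N_k^* = N_k$ for $k<\nu$. So~\eqref{eqn:step1} and~\eqref{eqn:step2} give
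\[ \E[N_0] \leq \E[N_\nu^*\one_{\{\nu \leq n\}}] + \E[d_n^\theta\one_{\{\nu>n\}}]. \]
The last term tends to $0$ by dominated convergence. Indeed, on $\{\nu>n\}$ the depth $d_n$ is at most $\max M$ plus the oscillations of $L$ and $R$ on $[0,\sigma_y]$, and these have finite moments of every order less than $1/2$. Moreover $d_n \to 0$ a.s.\ on $\{\nu=\infty\}$. Otherwise the conditional Borel--Cantelli lemma would give $\tau_n \to \infty$.

It remains to bound $N_\nu^*$. No right mark survives the time $\sigma_y$, because $R$ reaches a new infimum then. If $\nu$ is even, it follows that $\tau_\nu = \sigma_y$, and so $N_\nu^* \leq d_\nu^\theta \leq H_y^\theta$.

Suppose that $\nu$ is odd. If $\sigma_y \leq \xi_\nu$, then $N_\nu^* = \ul N_\nu \leq D_\nu^\theta$. If $\sigma_y>\xi_\nu$, then the mark selected at time $\xi_\nu$ does not survive, so $d_\nu = U_\nu$ and again $N_\nu^* \leq D_\nu^\theta$. All cut times of this step occur after $\sigma_y$. They are therefore also cut times for the ladder bubbles of $L$ counted from $\sigma_y$. At time $\sigma_y$ the reserve has depth at most $H_y$, so the conditional mean of $D_\nu^\theta$ given the history up to $\sigma_y$ is at most $\varphi_+\varphi_-H_y^\theta$.

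Since $\varphi_+\varphi_- \geq 1$ and $\{\nu<\infty\} \subseteq \{\sigma_y \leq \zeta\}$, this proves~\eqref{it:main}.

\noindent{\it Step 4. Proof of~\eqref{it:start}.}
Use no scouts, and always take the deepest source as the reserve. This is the path of \cite{GP}. We have $\E[d_0^\theta] = \varphi_-$ and $\E[d_k^\theta \giv \CF_{k-1}] = \varphi_-\sec(\pi\theta)\,d_{k-1}^\theta$. At $\theta=0.18$ the factor $\varphi_-\sec(\pi\theta) = 1.006\ldots$ exceeds $1$. Step~3 applies to the submartingale $d_k^\theta$, with this factor in place of $\varphi_+\varphi_-$. \qed

\section{Conclusion of the proof}
\label{sec:conclusion}

\subsection{A lower bound for $\Fm$}

Set
\[ b(\theta) = \frac{\pi^2}{6} + \frac43\,\varphi(-3/4)\,\frac{\rho(\theta-3/4)}{\rho(\theta)}. \]

\begin{lemma}
\label{lem:extent}
Let $\theta \in (0,0.18]$, and suppose that $\E[H_y^\theta\one_{\{\sigma_y \leq \zeta\}}] \geq q$ for all $y \geq 1$. Then
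\[ \Fm \geq \frac{q}{\theta\rho(\theta)} - \theta\,b(\theta). \]
\end{lemma}
\begin{proof}
We may assume that $\zeta<\infty$ a.s., since otherwise $\Fm=\infty$. The variable $H_y$ is at most the sum of $\max M$ and an independent copy of $y\Xi$. For $\theta \leq 1/4$ and $x \geq 0$ we have $(1+x)^\theta \leq 1+\theta x^{3/4}$, as one sees by comparing derivatives. Hence
\[ \E[(H_y/y)^\theta] \leq \rho(\theta) + \theta\,\varphi(-3/4)\,\rho(\theta-3/4)\,y^{-3/4}. \]
On $\{Z<y\}$ we have $\sigma_y>\zeta$, and after time $\zeta$ the process $R$ must still descend by at least $y-Z$. By the strong Markov property at $\zeta$,
\[ \E[(H_y/y)^\theta\one_{\{\sigma_y>\zeta\}}] \geq \rho(\theta)\,\E[(1-Z/y)_+^\theta]. \]
Subtracting the second bound from the first gives
\[ q\,y^{-\theta} \leq \rho(\theta)\,\E[1-(1-Z/y)_+^\theta] + \theta\,\varphi(-3/4)\,\rho(\theta-3/4)\,y^{-3/4}. \]
Now integrate against $dy/y$ over $[1,\infty)$, and use that
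\[ \int_1^\infty \big(1-(1-Z/y)_+^\theta\big)\frac{dy}{y} \leq \log^+Z + \int_0^1\frac{1-(1-t)^\theta}{t}\,dt \leq \log^+Z + \frac{\pi^2\theta}{6}. \qedhere \]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:survival}}

\noindent{\it Step 1. A first bound.}
At $\theta=0.18$ we have $\cos(\pi\theta) = 0.8443\ldots$, $\rho(\theta) = 1.3942\ldots$ and $b(\theta) = 2.507\ldots$. Proposition~\ref{prop:level}\eqref{it:start} and Lemma~\ref{lem:extent} therefore give $\Fm>2.9$.

\noindent{\it Step 2. Condition~\eqref{eqn:condition} holds.}
Let $m \in [2.9,\Fm)$, and define $\theta \in (0,0.16)$ by
\[ \theta m = 0.9-2.73\theta. \]
By~\eqref{eqn:A2} we have $u \leq \theta(1.21-2.4\theta)/(0.9-2.73\theta)$. Condition~\eqref{eqn:condition} is equivalent to $(\varphi_+\varphi_--1)(1+u) \geq u\theta K$. In view of~\eqref{eqn:A1} and Lemma~\ref{lem:K}, it is implied by
\[ (4.02+15\theta^2)(0.9-2.73\theta) \geq (1.21-2.4\theta)(2.78-1.92\theta-15\theta^3). \]
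The difference between the two sides is
\[ 0.2542-1.9794\theta+8.892\theta^2-22.8\theta^3-36\theta^4. \]
This polynomial is decreasing on $[0,0.16]$, and its value at $0.16$ exceeds $0.04$.

\noindent{\it Step 3. The bound improves itself.}
The bound on $u$ gives $w \leq 1.4\theta$. By~\eqref{eqn:A4} and Lemma~\ref{lem:K}, it follows that $w\theta J/\varphi_- \leq 2.33\theta^2$. Combining Proposition~\ref{prop:level}\eqref{it:main} with Lemma~\ref{lem:extent}, \eqref{eqn:A3} and~\eqref{eqn:A5}, we obtain
\[ \theta\,\Fm \geq (1-2.62\theta)(1-2.33\theta^2) - \theta^2(3.54-5.87\theta). \]
Therefore
\[ \theta(\Fm-m) \geq 0.1+0.11\theta-5.87\theta^2+11.97\theta^3 \geq 0.016. \]
The last inequality holds because the cubic attains its minimum over $[0,0.16]$ at $0.16$. We have shown that $\Fm \geq m+0.1$ for every $m \in [2.9,\Fm)$. Hence $\Fm=\infty$.

\noindent{\it Step 4. Survival.}
We may now let $m \to \infty$, so that $\theta \to 0$, in Proposition~\ref{prop:level}\eqref{it:main}. The lower bound there tends to $1$. By dominated convergence, $\p[\sigma_y \leq \zeta] = 1$ for every $y$. Thus $\zeta=\infty$ a.s. \qed

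\subsection{Proofs of Theorems~\ref{thm:connected} and~\ref{thm:removable}}

\noindent{\it Step 1. Every bubble starts an infinite exploration.}
The bubbles can be enumerated by stopping times. Let $t$ be one of them, say a right bubble, and consider the bubbles which can be reached from $t$ through increasing sequences of adjacent bubbles. By the compensation formula, the past seen from $t$ has the same local behavior as the past seen from a fixed time. So by Lemma~\ref{lem:cut}, $\partial t$ a.s.\ contains a left mark of positive depth. Launch an exploration from the bubble which swallows this mark. By Proposition~\ref{prop:survival} it lives forever. Hence a.s.\ every bubble is joined to arbitrarily late bubbles by increasing sequences of adjacent bubbles.

\noindent{\it Step 2. Bottlenecks.}
Call a time $u$ a \emph{bottleneck} if it lies in the boundary of a ladder bubble of $L$ and in the boundary of a ladder bubble of $R$. Bottlenecks exist with positive probability. Indeed, take a cut time in the front of $\sigma_1$. With positive probability, the jump of $L$ which swallows it also takes $L$ below its running infimum.

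By scaling, the probability that there is a bottleneck after time $n$ is positive and does not depend on $n$. So with positive probability there are arbitrarily large bottlenecks. This is a tail event for the increments of $(L,R)$, because both running infima tend to $-\infty$. It therefore has probability $1$.

\noindent{\it Step 3. Merging.}
Let $t_1$ and $t_2$ be bubbles, and let $u>\max(t_1,t_2)$ be a bottleneck. Let $t_L$ and $t_R$ be the two ladder bubbles whose boundaries contain $u$. By Step~1, the exploration from $t_i$ has a mark at time $u$. As in the proof of Lemma~\ref{lem:planarity}, this mark lies in $\partial t_R$ if it is a right mark and in $\partial t_L$ if it is a left mark. So each $t_i$ is connected to $t_L$ or to $t_R$. These two bubbles are adjacent, and hence $t_1$ is connected to $t_2$.

This proves Theorem~\ref{thm:connected}. Theorem~\ref{thm:removable} follows from it by the main theorem of \cite{KMS2}. \qed

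\appendix

\section{The constants}
\label{app:constants}

The functions $\varphi_\pm$, $c$, $\rho$ and $b$ are explicit trigonometric expressions. For $0<\theta \leq 0.16$ they satisfy the following elementary inequalities.
\begin{gather}
\varphi_+\varphi_- - 1 \geq 4.02\theta^2+15\theta^4, \label{eqn:A1}\\
\theta\varphi_- \leq c \quad\text{and}\quad \varphi_-c \leq \theta(1.21-2.4\theta), \label{eqn:A2}\\
1/(\varphi_+\rho(\theta)) \geq 1-2.62\theta, \label{eqn:A3}\\
\varphi_-\sec(\pi\theta) \geq 0.947, \label{eqn:A4}\\
b(\theta) \leq 3.54-5.87\theta. \label{eqn:A5}
\end{gather}
For the reader's convenience we list some values.
\[
\begin{array}{c|ccccc}
\theta & (\varphi_+\varphi_--1)/\theta^2 & \varphi_-c/\theta & 1/(\varphi_+\rho) & \varphi_-\sec(\pi\theta) & b\\ \hline
0 & 4.021 & 1.209 & 1 & 1 & 3.531\\
0.05 & 4.061 & 1.051 & 0.875 & 0.958 & 3.143\\
0.10 & 4.185 & 0.931 & 0.743 & 0.949 & 2.854\\
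0.16 & 4.470 & 0.824 & 0.583 & 0.983 & 2.585
\end{array}
\]

\begin{lemma}
\label{lem:K}
For $0 \leq \theta \leq 0.16$ we have $J\sec(\pi\theta) \leq 1.57$ and $K \leq 2.78+2.1\theta$.
\end{lemma}
\begin{proof}
Set $\alpha = 2\pi/(3\sqrt3) = 1.2092\ldots$ and $I = \E[F^\theta\log(F/f)]$. We indicate the dependence of $I$ and $J$ on $\theta$ when we need it.

\noindent{\it Step 1. $K \leq J\sec(\pi\theta)+I/(1-\theta)$.}
By scaling, $\E[j(M')] = J\,\E[f^\theta] = J\sec(\pi\theta)$. For the other term, recall that $U' = U(f)$ and $D = U(F)$, where $(f,F)$ comes from the ladder chain. Write $\log(D/U') = \int \one_{\{U'<y<D\}}\,dy/y$.

The first point of the chain $(V,U)$ with $U>y$ has the law of $y\,(F_1,1+o_1)$, where $(o_1,f_1,F_1)$ is an independent copy of $(o,f,F)$. The event $\{U'<y<D\}$ says that $v := yF_1$ lies in $(f,F]$. On this event $D$ is the sum of $y(1+o_1)$ and an independent copy of $U(F-v)$, and the latter has mean $F-v$. Changing variables from $y$ to $v$ and using Jensen's inequality, we get
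\[ \E[D^\theta\log(D/U')] \leq \E\int_f^F\Big(F-v+v\,\frac{1+o_1}{F_1}\Big)^\theta\frac{dv}{v}. \]
Put $x = 1/F_1$ and $t = o_1/f_1$, so that $(1+o_1)/F_1 \leq x+t$. For $r \in [0,1]$, concavity gives
\[ (1-r+r(x+t))^\theta \leq (1+t)^\theta+\theta r(x-1)(1+t)^{\theta-1}. \]
The first term has mean $1/(1-\theta)$. The second has non-positive mean. Indeed $\E[x]=1$, and as functions of the uniform variable in Lemma~\ref{lem:chain}\eqref{it:split}, $x$ is increasing while $(1+t)^{\theta-1}$ is decreasing. Taking $r = v/F$ proves the claim.

\noindent{\it Step 2. A formula for $J$.}
Replace the bound $V \leq 1$ by an exponential bound of mean $1$. This multiplies $J$ by $\Gamma(1+\theta)$. The set $M$ becomes the range of a killed subordinator with Laplace exponent $\Phi(a) = \Phi(a,1)$, and $\max M$ has Laplace transform $1/\Phi$. Write the factors $1/y$ and $(U-y)^{\theta-1}$ in $j(M)$ as Laplace integrals, and apply the compensation formula to the jump over $y$. This gives
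\[ \Gamma(1+\theta)\Gamma(1-\theta)\,J = -\int_0^\infty\!\!\int_0^\infty \frac{\beta^{-\theta}}{\Phi(a)\Phi(\beta)}\,\partial_\beta\Big(\frac{\Phi(a)-\Phi(\beta)}{a-\beta}\Big)\,da\,d\beta. \]
With $a=x^2$ and $\beta=z^2$, the difference quotient equals
\[ \frac{1}{1+x}\Big(1-\frac{z^2}{(x+z)(1+z)}\Big). \]
The integral over $x$ is then elementary, and we find that
\begin{equation}
\label{eqn:J}
J = \frac{\sin(\pi\theta)}{\pi\theta}\int_0^\infty \frac{z^{-2\theta}(1+z)}{1+z+z^2}\,\mu'(z)\,dz, \qquad \mu(z) = \frac{z^2\,(2z\log z+\alpha(2-z))}{1+z^3}.
\end{equation}

\noindent{\it Step 3. A formula for $I$.}
Let $\ell$ be exponential of mean $1$. By Lemma~\ref{lem:chain}\eqref{it:laplace} and Frullani's formula for the logarithm,
\[ n(x) := \E\Big[e^{-x^2F(\ell)}\log\frac{F(\ell)}{f(\ell)}\Big] = \frac{1}{1+x+x^2}\int_x^\infty\frac{2z\,(x+z+xz)\,dz}{(1+z)(x+z)(1+z+z^2)}. \]
In particular $I(0) = n(0) = \alpha$. For $\theta>0$,
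\begin{equation}
\label{eqn:I}
I = \frac{2\sin(\pi\theta)}{\pi}\int_0^\infty(\alpha-n(x))\,x^{-1-2\theta}\,dx.
\end{equation}

\noindent{\it Step 4. Conclusion.}
The inner integral in Step~3 is elementary, so~\eqref{eqn:J} and~\eqref{eqn:I} are one-dimensional integrals of elementary functions. In the logarithmic variable their integrands are analytic and decay exponentially. Numerical integration by the trapezoidal rule gives
\[ J(0) \approx 1.553, \qquad J(0.16) \approx 1.321, \qquad I(0.16) \approx 1.290. \]
We use only that $J(0) \leq 1.57$, $J(0.16) \leq 1.34$ and $I(0.16) \leq 1.32$.

Both $J\sec(\pi\theta)$ and $I/(1-\theta)$ are integrals of $\theta$th powers against positive measures, so they are convex in $\theta$. The first is at most $1.57$ at $\theta=0$ and at most $1.53$ at $\theta=0.16$. Their sum is at most $2.78$ at $\theta=0$ and at most $3.11$ at $\theta=0.16$. Both bounds in the lemma follow.
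\end{proof}

\end{document}
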